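\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Generalized torsion in mapping class groups]{Generalized torsion and the sharp gap for stable commutator length in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an orientable surface of finite type.
We will find a subgroup of finite index in the mapping class group of $S$ which satisfies the Duncan--Howie inequality:
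if the $n$--th power of a non-trivial element is a product of $p$ commutators, then $n\le 2p-1$.
Thus every non-trivial element of this subgroup has stable commutator length at least $1/2$.
This constant is independent of $S$ and is best possible.

As a consequence, mapping class groups virtually have no generalized torsion elements.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $S$ be a connected orientable surface of finite type, and $\Mod(S)$ its mapping class group.
By a classical theorem of Serre, one can get rid of the torsion of $\Mod(S)$ by passing to a subgroup of finite index.
In this article we ask whether the same is true for the following weaker kind of torsion.

\begin{definition}
An element $g\ne 1$ of a group $G$ is a \emph{generalized torsion element} if the identity lies in the semigroup generated by the conjugates of $g$ in $G$.
Its \emph{order} is the least $k\ge 1$ such that the identity is a product of $k$ conjugates of $g$.
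\end{definition}

For example, the braid group $B_3$ is a torsion-free mapping class group, but the half twist conjugates $\sigma_1\sigma_2^{-1}$ to its inverse.

The usual way to exclude generalized torsion is to construct a bi-ordering, and this works for pure braid groups \cite{KR2003}.
However, a non-trivial finitely generated bi-orderable group maps onto $\Z$.
For closed surfaces of genus at least three, the existence of a finite index subgroup of $\Mod(S)$ which maps onto $\Z$ is a well-known question of Ivanov; see \cite{Ho2026} for a recent account.
Our first result needs no answer to that question.

\begin{theorem}\label{thm:torsion}
The group $\Mod(S)$ has a subgroup of finite index without generalized torsion elements.
\end{theorem}

We derive this from an estimate of stable commutator length.
For $g\in G$, the number $\scl_G(g)$ is the infimum of $p/n$ over all expressions of a power $g^n$, $n\ge1$, as a product of $p$ commutators in $G$.
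It is $\infty$ if there is no such expression.
Ito, Motegi and Teragaito \cite[Theorem~2.4]{IMT2019} showed that a generalized torsion element $g$ of order $k$ satisfies
\begin{equation}\label{eq:IMT}
\scl_G(g)\le \frac12-\frac1k .
\end{equation}
So the lower bound needed to exclude all orders at once is exactly $1/2$.
Duncan and Howie \cite{DH1991} proved this bound for free groups, and Heuer \cite{He2019} for right-angled Artin groups, and hence for fundamental groups of special cube complexes.
See \cite{Ch2018,CH2019,IK2018} for free products and graphs of groups.

In mapping class groups, positivity of $\scl$ was first shown for separating Dehn twists by Endo and Kotschick \cite{EK2001}.
Calegari and Fujiwara \cite{CF2010} treated pseudo-Anosov classes no power of which is conjugate to its inverse.
The strongest general result is due to Bestvina, Bromberg and Fujiwara \cite[Theorem~B]{BBF2016}:
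there are a finite index subgroup $G<\Mod(S)$ and a constant $\varepsilon(G)>0$ such that $\scl_G(g)>\varepsilon(G)$ for all $g\ne1$.
This excludes generalized torsion elements of order two.
It leaves open whether the gap $1/2$ of free groups can be reached in some subgroup of finite index.
We show that it can.

\begin{theorem}\label{thm:main}
The group $\Mod(S)$ has a normal subgroup $\Gamma$ of finite index with the following property.
If $1\ne g\in\Gamma$, $n\ge1$, and $g^n$ is a product of $p$ commutators in $\Gamma$, then
\[
n\le 2p-1 .
\]
In particular, $\scl_\Gamma(g)\ge 1/2$ for every non-trivial $g\in\Gamma$.
\end{theorem}

The conclusion passes to subgroups of $\Gamma$.
Hence Theorems~\ref{thm:torsion} and \ref{thm:main} hold for every group which embeds in a mapping class group.
We also obtain exact values.

\begin{corollary}\label{cor:commutator}
Let $H$ be a subgroup of $\Gamma$, and let $a,b\in H$ be elements which do not commute.
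Then $[a,b]$ is not a proper power in $\Gamma$, and $\scl_H([a,b])=1/2$.
\end{corollary}

Thus, unless $\Mod(S)$ is virtually abelian, no subgroup of finite index has a gap larger than $1/2$.

\begin{remark}
For $S$ as in Section~\ref{sec:geometry}, we may take as $\Gamma$ any finite index normal subgroup which acts trivially on $H_1(S;\Z/3)$ and avoids a certain finite set of non-trivial elements.
We give no bound for the index.
\end{remark}

The estimates of $\scl$ in \cite{BBF2016,CF2010} come from quasimorphisms, whose defects absorb the additive errors of coarse geometry.
Since the bound $1/2$ is attained, we cannot afford any such loss.
Instead, we construct a function on $\Mod(S)$ which measures progress along $g$, and use it to assign an \emph{integer} to each piece of a surface bounding $g^n$.
The errors disappear when we round to an integer.

Several ingredients have antecedents.
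The final count is a coarse version of the counting arguments for free products and graphs of groups in \cite{DH1991,Ch2018,IK2018,CH2019}.
Our walls are analogous to the curtains of Petyt, Spriano and Zalloum \cite{PSZ2024}.
The conditions imposed on $\Gamma$ imitate those which define special cube complexes \cite{HW2008}; compare also \cite{LM2007} for separability in $\Mod(S)$.
Shortest cut systems were used by Ol'shanskii \cite{Ol1989} for quadratic equations in hyperbolic groups, and Lemma~\ref{lem:cycle} is an argument with the projection axioms of \cite{BBF2015}.

\section{Geometry of mapping class groups}\label{sec:geometry}

Until the proof of Theorem~\ref{thm:main}, we assume that $S$ is a closed surface with finitely many (possibly no) punctures, and that a pants decomposition of $S$ has at least two curves.
Let $X$ denote $\Mod(S)$ with a word metric.
Paths in $X$ are edge paths in the Cayley graph.

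\subsection{Subsurface projections and coordinates}

A \emph{curve} is an isotopy class of essential simple closed curves.
A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants; this includes $S$ and the annuli about curves.
Two distinct domains $V,W$ are disjoint ($V\perp W$), or nested, or overlap ($V\pitchfork W$).
The annulus about a boundary curve of a non-annular domain $W$ counts as disjoint from $W$.
We say that $V$ \emph{meets} $W$ if they are equal, nested or overlapping.

Let $\CC(W)$ be the curve graph of $W$.
Fix a marking of $S$, choose a vertex $\pi_W(1)$ in its projection to each $\CC(W)$, and put $\pi_W(x)=x\,\pi_{x^{-1}W}(1)$ for $x\in X$.
Then $\pi_{vW}(vx)=v\,\pi_W(x)$ holds exactly.
If $V\pitchfork W$ or $V\subsetneq W$, then $\rho^V_W$ denotes the projection of $\partial V$ to $\CC(W)$.
As usual, $d_W(\cdot,\cdot)$ is the diameter of the union of the projections to $\CC(W)$.

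A curve $\alpha$ is \emph{$r$--short at $x$} if $d_V(x,\alpha)\le r$ for every domain $V$ to which $\alpha$ projects.
A domain $W$ is \emph{$r$--near $x$} if $d_V(x,\rho^W_V)\le r$ whenever $V\pitchfork W$ or $V\supsetneq W$.

We use the following standard facts, in which $E$ is a constant depending only on $S$.

\begin{enumerate}
\item[(P1)] \cite{MM1999,MM2000}
Each $\CC(W)$ is $E$--hyperbolic, and $\pi_W$ is $E$--Lipschitz with $E$--dense image.
A mapping class which preserves $W$ and is pseudo-Anosov on it acts loxodromically on $\CC(W)$.
If $W$ is an annulus, then $\CC(W)$ is $(1,E)$--quasi-isometric to $\R$, the stabilizer of $W$ fixes both ends, and a multitwist with exponent $m$ about the core of $W$ has translation length $|m|$.

\item[(P2)] \cite{Be2006}
If $V\pitchfork W$, then $\min\{d_V(x,\rho^W_V),\,d_W(x,\rho^V_W)\}\le E$ for all $x\in X$.

\item[(P3)] \cite{MM2000}
If $V\subsetneq W$ and $d_V(x,y)>E$, then $\rho^V_W$ lies within $E$ of every geodesic from $\pi_W(x)$ to $\pi_W(y)$.

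\item[(P4)] \cite{MM2000,BM2011}
Any two points of $X$ are joined by a path (a hierarchy path) such that, whenever $x,z,y$ occur on it in this order, $\pi_W(z)$ lies within $E$ of a geodesic from $\pi_W(x)$ to $\pi_W(y)$ for every $W$.
Any three points have a centroid, whose projection to every $\CC(W)$ lies within $E$ of all sides of a geodesic triangle spanned by their projections.

\item[(P5)] \cite[Section~3.1]{BKMM2012}
Given $W$ and $x,y\in X$, there is $z\in X$ such that $W$ is $E$--near $z$, $d_V(z,x)\le E$ for $V\subset W$, and $d_V(z,y)\le E$ for $V\perp W$.

\item[(P6)] \cite{MM2000}, \cite[Section~3.1]{BKMM2012}
For each $r$, only finitely many curves are $r$--short at $1$.
Every curve is $r$--short at $1$ for some $r$.
\end{enumerate}

Throughout, $O(1)$ denotes a quantity whose absolute value is bounded in terms of $S$ and the choices made so far.
It never depends on the number $K$, the group $\Gamma$ or the element $g$ chosen later.

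Let $W$ be an annulus.
Under the identification of $\CC(W)$ with $\R$ in (P1), each mapping class preserving $W$ is within $O(1)$ of a translation.
If $g$ is such a class, of infinite order, then $g^m$ is within $O(1)$ of the translation by $mL$ for all $m\in\Z$, where $|L|$ is the translation length of $g$.
So we may change the resulting function $X\to\R$ by $O(1)$ on each $\langle g\rangle$--orbit to get a function $f$ with
\begin{equation}\label{eq:equivariant}
f(gx)=f(x)+L .
\end{equation}
Fix $E'=O(1)$, with $E'\ge E$, so that all these functions satisfy
\begin{equation}\label{eq:annular}
\bigl|\,|f(x)-f(y)|-d_W(x,y)\,\bigr|\le E' \qquad (x,y\in X).
\end{equation}

\begin{definition}
A \emph{coordinate on} an annulus $W$ is a function $f\colon X\to\R$ satisfying \eqref{eq:annular}.
A \emph{coordinate on} a non-annular domain $W$ is a function
$f(x)=(\pi_W(x)\mid\beta)_\alpha+\lambda$,
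where $(\cdot\mid\cdot)_\cdot$ is the Gromov product, $\alpha,\beta$ are vertices of $\CC(W)$, and $\lambda\in\R$.

A point $z$ is \emph{$r$--between} $x$ and $y$ if $f(z)\le\max\{f(x),f(y)\}+r$ for every coordinate $f$ on every domain.
\end{definition}

If $f$ is a coordinate on $W$, then so is $\pm f+\lambda$, and $f\circ v^{-1}$ is a coordinate on $vW$.

\begin{lemma}\label{lem:coordinates}
There is a constant $c\ge1$, $c=O(1)$, with the following properties.
\begin{enumerate}
\item A coordinate $f$ on $W$ changes by at most $c$ along an edge, and $|f(x)-f(y)|\le d_W(x,y)+c$.
Given $W,x,y$, some coordinate $f$ on $W$ has $f(y)-f(x)\ge d_W(x,y)-c$.

\item Any two points are joined by a \emph{monotone path}, that is, a path each of whose vertices is $c$--between any earlier and any later vertex.
Any three points have a \emph{median}, that is, a point which is $c$--between each two of them.

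\item Let $V\pitchfork W$ or $V\subsetneq W$, and let $f$ be a coordinate on $W$.
Then there is $\kappa\in\R$ such that every coordinate on $V$ varies by at most $c$ on each of the sets $\{f\le\kappa\}$ and $\{f\ge\kappa+c\}$.

\item Say that coordinates $f,f'$ \emph{cross} if, for some $a,a'\in\R$, each of $\{f\le a\}$ and $\{f\ge a+c\}$ intersects each of $\{f'\le a'\}$ and $\{f'\ge a'+c\}$.
Coordinates on domains which meet do not cross.

\item If $f,f'$ are coordinates on the same annulus $W$, then $f'$ is within $c$ of $\pm f+\lambda$ for some $\lambda$.
The sign is $+$ if $f'=f\circ v^{-1}$ with $vW=W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each assertion remains true when $c$ is increased.
Assertions (1) and (5) follow from (P1).
A coordinate is monotone up to $O(1)$ along geodesics of the curve graph, so (2) follows from (P4).

For (3), take an interval of length $O(1)$ about the value of $f$ at $\rho^V_W$.
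If $V\pitchfork W$ and $f(x)$ is outside this interval, then $d_V(x,\rho^W_V)\le E$ by (P2).
If $V\subsetneq W$ and $f(x),f(y)$ lie on the same side of it, then a geodesic from $\pi_W(x)$ to $\pi_W(y)$ stays far from $\rho^V_W$, and $d_V(x,y)\le E$ by (P3).

For (4), suppose first that the domains are distinct.
We may assume that (3) applies with $f$ on $W$ and $f'$ on $V$, and that it holds with a constant $c'<c$.
Then $\{f\le a\}\subset\{f\le\kappa\}$ or $\{f\ge a+c\}\subset\{f\ge\kappa+c'\}$, so $f'$ varies by less than $c$ on one of these two sets.
For two coordinates on one annulus, use (5).
For two coordinates on one non-annular domain, approximate by a tree the four vertices defining $f,f'$ and the projections of four points exhibiting a crossing.
The additive error is $O(1)$.
For large $c$ we get two points in the interiors of edges of a tree such that each side of one intersects each side of the other, which is impossible.
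\end{proof}

From now on, ``between'' means ``$c$--between''.
Subpaths and reverses of monotone paths are monotone.
If $z$ is between $x$ and $y$, then $\pi_V(z)$ is within $O(1)$ of a geodesic from $\pi_V(x)$ to $\pi_V(y)$ for every $V$.
This is clear for annuli, and otherwise it follows by considering the coordinate $(\pi_V(\cdot)\mid\pi_V(z))_{\pi_V(x)}$.

\begin{lemma}\label{lem:near}
There is a constant $c_1\ge10c$, $c_1=O(1)$, with the following property.
If $z$ is between $x$ and $y$, and a coordinate $f$ on $W$ satisfies $f(x)+c_1\le f(z)\le f(y)-c_1$, then $W$ is $c_1$--near $z$.
\end{lemma}

\begin{proof}
For large $c_1$, both $d_W(x,z)$ and $d_W(z,y)$ exceed $2E$.
Let $V\pitchfork W$.
If $d_V(z,\rho^W_V)$ is large, then one of $x,y$, say $x$, has $d_V(x,\rho^W_V)>E$.
Then (P2) gives $d_W(x,z)\le2E$, a contradiction.
Let $V\supsetneq W$.
By (P3), $\rho^W_V$ is within $E$ of geodesics from $\pi_V(z)$ to both $\pi_V(x)$ and $\pi_V(y)$.
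Since $(\pi_V(x)\mid\pi_V(y))_{\pi_V(z)}=O(1)$, we get $d_V(z,\rho^W_V)=O(1)$.
\end{proof}

\subsection{Choice of the subgroup}

We fix a large number $K$.
It will only be required to exceed finitely many constants of the form $O(1)$.
Assertion (2) below goes back to \cite{BBF2015}.

\begin{proposition}\label{prop:subgroup}
There is a torsion-free normal subgroup $\Gamma$ of finite index in $\Mod(S)$ such that the following hold for all $v\in\Gamma$, $x\in X$ and domains $W,W'$.
\begin{enumerate}
\item If $v\ne1$, then either $v$ preserves a non-annular domain and is pseudo-Anosov on it, or $v$ is a multitwist with an exponent of absolute value at least $K$.
\item Either $vW=W$ or $vW\pitchfork W$.
\item If $W$ and $W'$ meet and both are $20K$--near $x$, then $vW$ meets $W'$.
\item If both $W$ and $vW$ are $20K$--near $x$, then $vW=W$.
\item If $W=vW$ is non-annular and $20K$--near $x$, and $d_V(x,vx)\le20K$ for all $V\subset W$, then $v$ acts trivially on $\CC(W)$.
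\end{enumerate}
\end{proposition}

\begin{proof}
The boundary curves of a domain which is $20K$--near $1$ are $20K$--short at $1$.
So there are finitely many such domains by (P6).
For each of them choose a finite set $F(W)$ of curves as follows.
If $W$ is an annulus, take its core.
Otherwise take curves in $W$ which fill $W$, and such that a mapping class fixing each of them acts trivially on $\CC(W)$.
This is possible because the stabilizer of a filling set acts on $\CC(W)$ through a finite group.

Choose $M$ so that all these curves are $M$--short at $1$.
Let $F$ be a finite set of curves which contains all curves that are $(M+40K)$--short at $1$, and a representative of each $\Mod(S)$--orbit of pairs of disjoint curves.
Write $T_\alpha$ for the Dehn twist about $\alpha$.
Since $\Mod(S)$ is residually finite \cite{Gr1974,Iv1992}, it has a normal subgroup $\Gamma$ of finite index which acts trivially on $H_1(S;\Z/3)$ and contains none of the following:
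\begin{itemize}
\item $T_\alpha T_\beta^{-1}$ for distinct $\alpha,\beta\in F$;
\item $[T_\alpha,T_\beta]$ for intersecting $\alpha,\beta\in F$;
\item the non-trivial multitwists with all exponents less than $K$ in absolute value, which form finitely many conjugacy classes.
\end{itemize}
By \cite[Corollary~1.8]{Iv1992}, all elements of $\Gamma$ are pure.
So $\Gamma$ is torsion-free and (1) holds.
For $v\in\Gamma$, the twists $T_{v\alpha}$ and $T_\alpha$ agree modulo $\Gamma$.
Therefore:
\begin{enumerate}
\item[(a)] if $\alpha,v\alpha\in F$, then $v\alpha=\alpha$;
\item[(b)] if $\alpha,\beta\in F$ intersect, then so do $v\alpha$ and $\beta$.
\end{enumerate}
Since $\Gamma$ is normal, we may translate any configuration by $\Mod(S)$.
In particular we may assume $x=1$.

By (a), $v$ never takes a curve to a distinct disjoint curve.
This proves (2) for annuli, and (3) when $W=W'$ is an annulus.
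In the other cases of (3), some curve of $F(W)$ intersects some curve of $F(W')$, and we apply (b).
Every domain is $E$--near some point by (P5), so (3) shows that $vW$ always meets $W$.
These two domains have the same complexity, so they are not properly nested.
This proves (2).

In (4), $v$ fixes each boundary curve of $W$ by (a).
Thus $vW$ is equal to or disjoint from $W$, and we apply (2).

In (5), $W$ is $20K$--near both $1$ and $v$.
So $d_V(1,v)\le40K$ for every $V$ which meets $W$.
For $\alpha\in F(W)$, the curve $v\alpha$ lies in $W$ and is $M$--short at $v$.
Hence $v\alpha\in F$, and $v\alpha=\alpha$ by (a).
\end{proof}

In Sections~\ref{sec:height} and \ref{sec:translates}, we fix this subgroup $\Gamma$ and a non-trivial element $g\in\Gamma$.

\section{Height functions}\label{sec:height}

For a closed interval $J$ and $t\in\R$, let $[t]_J$ be the point of $J$ nearest to $t$.

\begin{definition}
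A function $h\colon X\to\R$ is \emph{admissible} if there are a subdivision of $\R$ into closed intervals $J_i$ of length at least $K$, and coordinates $f_i$ on domains $W_i$, such that $[h]_{J_i}=[f_i]_{J_i}$ for all $i$.
Here either there is just one interval $J_0=\R$, or the $J_i$ are compact and indexed by $\Z$ in increasing order.
\end{definition}

If $a<b$ and $[a,b]\subset J_i$, then
\begin{equation}\label{eq:levels}
\{h\le a\}=\{f_i\le a\},\qquad \{h\ge b\}=\{f_i\ge b\}.
\end{equation}
Also, an interval of length $\ell\le 2K$ has a subinterval of length $\ell/2$ inside a single $J_i$.
These two remarks give the following.

\begin{lemma}\label{lem:hull}
Let $h$ be admissible, $Y\subset X$ and $0\le r<K$.
If $f(z)\le\sup_Yf+r$ for every coordinate $f$, then
$\inf_Yh-2r\le h(z)\le\sup_Yh+2r$.
In particular, $h$ changes by at most $2c$ along an edge.
\end{lemma}

The aim of this section is the next proposition.
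Its main point is (H2), which says that a definite amount of height can be gained at bounded cost at every level.

\begin{proposition}\label{prop:height}
There are an admissible function $h$ and a number $L\ge K$ such that $h(gx)=h(x)+L$ for all $x$, and the following hold.
\begin{enumerate}
\item[(H1)] Any two of the domains $W_i$ meet.
\item[(H2)] For every $s\in\R$ there are $x,y\in X$ with $h(x)\le s-K/10$, $h(y)\ge s+K/10$, and $d_V(x,y)\le7K$ for all domains $V$.
\item[(H3)] If $W_i$ is an annulus and $h(x)$ is at distance at least $c$ from $J_i$, then $f_i(x)$ is within $3c$ of $J_i$.
\end{enumerate}
\end{proposition}

A \emph{wall} is a pair $A=(f,[a,b])$, where $f$ is a coordinate and $a<b$, such that the sets $A^-=\{f\le a\}$ and $A^+=\{f\ge b\}$ are non-empty.
Its length is $|A|=b-a$.
We identify $A$ with $(f+\lambda,[a+\lambda,b+\lambda])$, and put $gA=(f\circ g^{-1},[a,b])$.
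Write $A<B$ if $X=A^+\cup B^-$.
This relation is transitive, because $B^+\cap B^-=\varnothing$.

A \emph{chain} of period $m\ge1$ is a sequence of walls $(A_i)_{i\in\Z}$ with $A_i<A_{i+1}$ and $gA_i=A_{i+m}$.
Its \emph{weight} is
\[
\sum_{i=1}^m\bigl(|A_i|-K\bigr).
\]

\begin{lemma}\label{lem:start}
If $g$ preserves a non-annular domain $Z$ and is pseudo-Anosov on it, then there is a chain of weight $K$.
\end{lemma}

\begin{proof}
It suffices to find a wall $A$ of length $2K$ with $A<gA$.
Let $\alpha$ be a vertex of $\CC(Z)$ which minimizes $D=d_Z(\alpha,g\alpha)$.

\smallskip\noindent
\textbf{Case 1}. $D\ge3K$.

We have $(\alpha\mid g^2\alpha)_{g\alpha}=O(1)$, since otherwise moving $\alpha$ towards $g\alpha$ would decrease $D$.
Put $f=(\pi_Z(\cdot)\mid g\alpha)_\alpha$ and $A=(f,[K/2,5K/2])$.
If $x\notin gA^-$, then $(\pi_Z(x)\mid g^2\alpha)_{g\alpha}>K/2$.
Hyperbolicity gives $(\pi_Z(x)\mid\alpha)_{g\alpha}=O(1)$, that is, $f(x)=D+O(1)$.
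So $x\in A^+$.

\smallskip\noindent
\textbf{Case 2}. $D<3K$.

Take $o\in X$ with $\pi_Z(o)$ within $E$ of $\alpha$.
For a large integer $q$, put $x=g^{-q}o$ and $y=g^qo$, and let $z$ be a median of $x,o,y$.
Since $g$ is loxodromic on $\CC(Z)$, the distance $d_Z(o,z)$ is bounded independently of $q$, while $d_Z(o,x)$ and $d_Z(o,y)$ tend to infinity.
So $Z$ is $c_1$--near $z$ by Lemma~\ref{lem:near}.
Both $d_Z(x,gx)$ and $d_Z(y,gy)$ are at most $3K+O(1)$, so thinness of quadrilaterals gives $d_Z(z,gz)\le4K$.
By Proposition~\ref{prop:subgroup}(5), there is $V\subsetneq Z$ with $d_V(z,gz)>20K$.

By (P3), the distances from $\pi_Z(o)$ to $\rho^V_Z$ and to $\rho^{gV}_Z$ are bounded independently of $q$.
For large $q$, (P3) therefore gives
\[
d_U(x,gx)\le E,\quad d_U(y,gy)\le E\qquad\text{for }U=V,\ gV .
\]
As $z$ is between $x,y$ and $gz$ is between $gx,gy$, it follows that $d_V(x,y)\ge19K$.
Choose a coordinate $f$ on $V$ with $f(x)=0$ and $f(y)\ge18K$, and put $A=(f,[K,3K])$.
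The coordinate $f\circ g^{-1}$ is $O(1)$ at $x$ and at least $17K$ at $y$.

Since $g$ is pseudo-Anosov on $Z$, we have $gV\ne V$, and so $gV\pitchfork V$.
By (P2), every point of $X$ is within $E$ of $\rho^{gV}_V$ in $\CC(V)$, or within $E$ of $\rho^V_{gV}$ in $\CC(gV)$.
The points $x$ and $y$ cannot satisfy the same alternative.
If $y$ satisfies the first and $x$ the second, then $X=A^+\cup gA^-$, as required.
Otherwise $X=A^-\cup gA^+$, and we use the wall $(-f,[-3K,-K])$.
\end{proof}

Suppose that all walls of a chain have length at least $K$.
Write $A_i=(f_i,J_i)$, normalized so that the intervals $J_i$ subdivide $\R$ in increasing order.
Since the walls are ordered, each $x\in X$ determines a unique $h(x)\in[-\infty,\infty]$ with $[h(x)]_{J_i}=[f_i(x)]_{J_i}$ for all $i$.
No edge joins $A_i^-$ to $A_i^+$.
Hence $h$ is finite at some point of a path from $A_0^-$ to $A_0^+$, and then at every point of $X$.
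Thus $h$ is admissible, and $h(gx)=h(x)+L$ with $L=|A_1|+\dots+|A_m|$.

By Lemma~\ref{lem:hull}, $L$ is at most $2c$ times the word length of $g$.
From any chain of positive weight we may delete the walls shorter than $K$ without decreasing the weight.
So the weights of all chains are bounded above.

\begin{proof}[Proof of Proposition~\ref{prop:height}]
We divide the construction into two cases.

\smallskip\noindent
\textbf{Case 1}. $g$ preserves an annulus $W_0$ and has translation length $L\ge K$ on $\CC(W_0)$.

Let $h=f_0$ be a coordinate on $W_0$ satisfying \eqref{eq:equivariant}, and $J_0=\R$.
Then (H1) and (H3) are trivial.

\smallskip\noindent
\textbf{Case 2}. There is no such annulus.

By Proposition~\ref{prop:subgroup}(1), Lemma~\ref{lem:start} applies.
Choose a chain whose weight differs from the supremum by less than $1$, and whose walls have length at least $K$.
Let $h$ be its admissible function, and $m$ its period.

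If $W_i\perp W_j$, then (P5) gives a point at which $f_i$ and $f_j$ are within $O(1)$ of the midpoints of $J_i$ and $J_j$.
Its height would be interior to both intervals.
This proves (H1).

\begin{claim}\label{cl:annuli}
If $W_i$ is an annulus, then $W_{i+1}\ne W_i$.
\end{claim}

\begin{proof}
Suppose that $W_{i+1}=W_i$, and write $J_i=[a,b]$, $J_{i+1}=[b,b']$.
By Lemma~\ref{lem:coordinates}(5), $f_{i+1}$ is within $c$ of $\pm f_i+\lambda$.
Since $f_i<b$ implies $f_{i+1}\le b$, the sign is $+$.
Looking at a point with $b-c\le f_i<b$, we get $\lambda\le2c$.

If $m\ge2$, replace $A_i$ and $A_{i+1}$ by the single wall $(f_i,[a,b'-3c])$, periodically.
Its negative side is $A_i^-$ and its positive side contains $A_{i+1}^+$.
So we get a chain whose weight is larger by $K-3c$, a contradiction.

If $m=1$, then $g$ preserves $W_i$, we have $L>2K-1$, and $f_{i+1}=f_i\circ g^{-1}+L$.
Thus $f_i(gx)\ge f_i(x)+L-3c$ for all $x$, and we are in Case~1.
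\end{proof}

We prove (H3).
Let $W_i$ be an annulus, and keep the notation $J_i=[a,b]$, $J_{i+1}=[b,b']$.
By (H1) and Claim~\ref{cl:annuli}, Lemma~\ref{lem:coordinates}(3) applies with $V=W_i$ and $f=f_{i+1}$.
Since $f_i$ varies by more than $c$ on $\{f_{i+1}\le b\}$, we have $\kappa<b$.
Hence $f_i$ varies by at most $c$ on $\{h\ge b+c\}$.
Let $\mu\ge b$ be its infimum there.
Move the right end of $A_i$ to $\mu$ and the left end of $A_{i+1}$ to $b+c$, periodically.
The result is a chain, and the weight changes by $\mu-b-c$.
So $\mu\le b+c+1$, and $b\le f_i\le b+3c$ on $\{h\ge b+c\}$.
The other side of $J_i$ is symmetric.

\begin{claim}\label{cl:window}
If $0<b-a<K$, then no wall $B$ with $|B|\ge5K$ satisfies $\{h\le a\}\subset B^-$ and $\{h\ge b\}\subset B^+$.
\end{claim}

\begin{proof}
The endpoints of the $J_i$ cut $[b,a+L]$ into at most $m+1$ intervals $J$.
Each lies in some $J_i$ and gives a wall $(f_i,J)$.
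By \eqref{eq:levels}, the wall $B$ followed by these walls is one period of a chain.
Its weight is at least $(L-K+5K)-(m+2)K$, which exceeds the old weight $L-mK$ by $2K$.
\end{proof}

It remains to prove (H2), which we do in both cases at once.
Choose
\[
s_1\in[s-3K/10,\,s-K/5],\qquad s_2\in[s+K/5,\,s+3K/10]
\]
at distance at least $K/20$ from all endpoints of the intervals, say $s_1\in J_i$ and $s_2\in J_j$.
Take a monotone path from a point $x_0$ with $h(x_0)\le s-K$ to a point $y_0$ with $h(y_0)\ge s+K$.
On it there are points $x_1,y_1$, in this order, with heights within $2c$ of $s_1,s_2$.
By Lemma~\ref{lem:near}, $W_i$ is $c_1$--near $x_1$, and $W_j$ is $c_1$--near $y_1$.
We show that
\begin{equation}\label{eq:bridge}
d_V(x_1,y_1)\le6K\quad\text{if $V$ meets both $W_i$ and $W_j$.}
\end{equation}

In Case~1 this is clear: either $V=W_0$, or both points are within $c_1$ of $\rho^{W_0}_V$.
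In Case~2, suppose that it fails, and take a coordinate $f$ on $V$ with $f(y_1)-f(x_1)\ge6K-c$.
Since $x_1$ is between $x_0$ and $y_1$, we have $f(x_0)\le f(x_1)+c$.
If some $z$ had $h(z)\le h(x_1)-c$ and $f(z)\ge f(x_1)+2c$, then the four points $x_0,x_1,z,y_1$ would show that $f$ crosses $f_i$.
So $f\le f(x_1)+2c$ on $\{h\le h(x_1)-c\}$.
Similarly $f\ge f(y_1)-2c$ on $\{h\ge h(y_1)+c\}$.
The wall $(f,[f(x_1)+2c,\,f(y_1)-2c])$ then contradicts Claim~\ref{cl:window}.
This proves \eqref{eq:bridge}.

By (P5), there is a point $x$ whose projections agree up to $O(1)$ with those of $y_1$ on domains disjoint from $W_i$, and with those of $x_1$ on all other domains.
Likewise there is a point $y$ which agrees up to $O(1)$ with $x$ on domains disjoint from $W_j$, and with $y_1$ on all other domains.
Then $h(x)=s_1+O(1)$ and $h(y)=s_2+O(1)$.
If $V$ is disjoint from $W_i$ or from $W_j$, then $d_V(x,y)=O(1)$.
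Otherwise $d_V(x,y)\le6K+O(1)$ by \eqref{eq:bridge}.
This proves (H2).
\end{proof}

\section{Translates of a height function}\label{sec:translates}

We fix $h$ and $L$ as in Proposition~\ref{prop:height}.
The following sets play the role of an axis of $g$.

\begin{definition}
Let $\Omega$ be the set of $z\in X$ which are between two points $x,y$ with $h(x)+c_1\le h(z)\le h(y)-c_1$.
For $r\ge0$, put
\[
\Lambda(r)=\{z\in X\mid f(z)\le\textstyle\sup_\Omega f+r\ \text{for every coordinate }f\}.
\]
For $u\in\Gamma$, put $h_u=h\circ u^{-1}$, $\Omega_u=u\Omega$ and $\Lambda_u(r)=u\Lambda(r)$.
We say that $u$ and $v$ \emph{touch} if $\Lambda_u(c)\cap\Lambda_v(c)\ne\varnothing$.
\end{definition}

The coset $u\langle g\rangle$ determines $\Omega_u$ and $\Lambda_u(r)$, and it determines $h_u$ up to adding a multiple of $L$.
We will often use two immediate facts.
\begin{itemize}
\item We have $\Omega\subset\Lambda(0)$, and a point between two points of $\Lambda(r)$ lies in $\Lambda(r+c)$.
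\item If $h(x)+2c_1\le s\le h(y)-2c_1$, then every monotone path joining $x$ and $y$ has an interior vertex in $\Omega$ whose height is within $2c$ of $s$.
\end{itemize}

We first consider translates which do not touch.

\begin{lemma}\label{lem:apart}
Suppose that $u$ and $v$ do not touch.
\begin{enumerate}
\item The function $h_u$ varies by $O(1)$ on $\Lambda_v(5c)$.
\item For $x\in\Lambda_u(5c)$, $y\in\Lambda_v(5c)$ and $z\in X$, we have
\[
\min\{|h_u(z)-h_u(y)|,\ |h_v(z)-h_v(x)|\}=O(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A monotone path joining two points of $\Omega_v$ lies in $\Lambda_v(c)$, so it misses $\Omega_u$.
Hence $h_u$ varies by at most $4c_1$ on $\Omega_v$, and (1) follows from Lemma~\ref{lem:hull}.

Suppose that both numbers in (2) are large.
A monotone path from $z$ to $y$ contains $w\in\Omega_u$ with $h_u(w)=h_u(z)+O(1)$.
By (1), $h_v(w)=h_v(x)+O(1)$, which is far from $h_v(z)$.
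So the subpath from $z$ to $w$ contains some $w'\in\Omega_v$.
Then $h_u(w')=h_u(y)+O(1)$ by (1), while $h_u(w')=h_u(z)+O(1)$ by Lemma~\ref{lem:hull}.
This is a contradiction.
\end{proof}

To treat translates which touch, we need a local description of $\Lambda(r)$.

\begin{lemma}\label{lem:local}
Let $z\in\Lambda(r)$, and let $x,y$ be any points with $h(x)+c_1\le h(z)\le h(y)-c_1$.
Let $f$ be a coordinate on a domain which meets $W_i$ whenever $J_i$ is within $c_1$ of $h(z)$.
Then $f(z)$ is within $r+3c$ of the interval with endpoints $f(x)$ and $f(y)$.
\end{lemma}

\begin{proof}
Otherwise, after changing the sign of $f$ if necessary, $f(z)>\mu+r+3c$, where $\mu=\max\{f(x),f(y)\}$.
Then some $w\in\Omega$ has $f(w)>\mu+3c$.
By the definition of $\Omega$, there is $w'$ with $f(w')>\mu+2c$ and $|h(w)-h(w')|\ge c_1$.
One of $w,w'$, call it $z'$, satisfies $|h(z')-h(z)|\ge c_1/2$.

The interval of length $c_1/2$ which starts at $h(z)$ and points towards $h(z')$ contains an interval $[a,a+c]$ lying in one $J_i$.
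By \eqref{eq:levels}, each of $\{f_i\le a\}$ and $\{f_i\ge a+c\}$ contains one of $z,z'$ and one of $x,y$.
So $f$ crosses $f_i$, contrary to Lemma~\ref{lem:coordinates}(4).
\end{proof}

The next proposition is the key to the proof.
It says that if two translates of the axis pass through a point at almost the same height, then their heights keep pace as long as they stay together.
In particular, an element of $\Gamma$ cannot fold any long part of the axis back onto itself.
The constant $O(1)$ in it is independent of $K$.

\begin{proposition}\label{prop:pace}
Let $u,v\in\Gamma$, $\varphi=h_u-h_v$ and $z,z'\in\Lambda_u(5c)\cap\Lambda_v(5c)$.
If $|\varphi(z)|\le K/100$, then $\varphi(z')=\varphi(z)+O(1)$.
\end{proposition}

\begin{proof}
A monotone path from $z$ to $z'$ lies in $\Lambda_u(6c)\cap\Lambda_v(6c)$.
Let $\omega$ be its longest initial subpath on which $|\varphi|\le K/50$.
We show that the values of $\varphi$ at the two ends of $\omega$ differ by $O(1)$.
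As $\varphi$ changes by at most $4c$ along an edge and $K$ is large, it then follows that $\omega$ is the whole path.

We have $\varphi=\sum_i\varphi_i$, where $\varphi_i=[h_u]_{J_i}-[h_v]_{J_i}$.
At each end of $\omega$, at most two terms are non-zero.
So it suffices to show that each $\varphi_i$ varies by $O(1)$ on $\omega$.
This is clear unless $[h_u]_{J_i}$ or $[h_v]_{J_i}$ varies by more than $10c_1$ on $\omega$.
By symmetry we may assume that the latter does, and that $u=1$.

Put $f=f_i\circ v^{-1}$.
There are $s\in\R$ and points $z_\pm$ on $\omega$ such that $[s-5c_1,s+5c_1]\subset J_i$, and $h_v(z_\pm)=f(z_\pm)$ is within $2c$ of $s\pm4c_1$.
Then $|h(z_\pm)-s|\le K/40$.
Let $x,y$ be given by (H2) for this $s$, and join them by a monotone path $\eta$.
Every point of $\eta$ is within $7K+O(1)$ of $x$ in every curve graph.

\begin{claim}
We have $vW_i=W_i$.
\end{claim}

\begin{proof}
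If $J_j$ is within $K/20$ of $s$, then $f_j(y)-f_j(x)\ge K/20$.
By Lemma~\ref{lem:near}, $W_j$ is $c_1$--near some point of $\eta$, and hence $8K$--near $x$.
This applies in particular to $j=i$.
By (H1) and Proposition~\ref{prop:subgroup}(3), the domain $vW_i$ meets every such $W_j$.

So Lemma~\ref{lem:local} applies to $f$ at $z_+$ and at $z_-$.
It shows that one of $f(x),f(y)$ is at least $s+2c_1$, and the other is at most $s-2c_1$.
Choose $z_0$ on $\eta$ with $|f(z_0)-s|\le c$.
By Lemma~\ref{lem:near}, $vW_i$ is $c_1$--near $z_0$, and hence $8K$--near $x$.
Now apply Proposition~\ref{prop:subgroup}(4).
\end{proof}

\noindent
\textbf{Case 1}. $W_i$ is not an annulus.

The point $z_0$ lies in $\Omega_v$, and $J_i$ is the only interval within $c_1$ of $h_v(z_0)$.
Apply Lemma~\ref{lem:local} to $h_v$, the point $z_0$, the pair $vx,vy$, and the coordinates on a domain $V\subset W_i=vW_i$.
Since $d_V(vx,vy)\le7K$, we obtain $d_V(z_0,vx)\le7K+O(1)$.
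Thus $d_V(x,vx)\le15K$ for all $V\subset W_i$.
By Proposition~\ref{prop:subgroup}(5), $v$ acts trivially on $\CC(W_i)$.
Hence $f=f_i$ and $\varphi_i=0$.

\smallskip\noindent
\textbf{Case 2}. $W_i$ is an annulus.

On $\Lambda(6c)$, the values of $f_i$ are within $O(1)$ of $J_i$.
This is trivial if $J_i=\R$.
Otherwise it follows from (H1), (H3) and Lemma~\ref{lem:local}, applied with two points of very small and very large height.
So $[h]_{J_i}=f_i+O(1)$ on $\omega$, and likewise $[h_v]_{J_i}=f+O(1)$ on $\omega$.
By Lemma~\ref{lem:coordinates}(5), $f_i-f$ is within $c$ of a constant.
Hence $\varphi_i$ varies by $O(1)$ on $\omega$.
\end{proof}

\section{Products of commutators and generalized torsion elements}

\subsection{Cycles with bounded projections}

The following lemma gives an error which is linear in the number of sides of a polygon.

\begin{lemma}\label{lem:cycle}
Let $I$ be a cyclically ordered set with $m\ge3$ elements, and let $\Theta\ge5\theta>0$.
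For each $i\in I$, let $d_i$ be a pseudo-metric on $I\setminus\{i\}$.
Assume that
\begin{equation}\label{eq:projection}
\min\{d_i(j,l),\,d_j(i,l)\}\le\theta\quad\text{for distinct }i,j,l .
\end{equation}
Call distinct $j,l$ \emph{neighbors} if $d_i(j,l)\le\Theta$ for all $i\ne j,l$.
If consecutive elements of $I$ are neighbors, then
\[
\sum_{i\in I}d_i(i^-,i^+)\le6\Theta(m-2),
\]
where $i^-$ and $i^+$ are the predecessor and the successor of $i$.
\end{lemma}

\begin{proof}
Consider a sequence $j_0,\dots,j_q$ whose consecutive terms are distinct.
The \emph{angle} at an interior term $j_s$ is $d_{j_s}(j_{s-1},j_{s+1})$.
Call the sequence \emph{straight} if all angles exceed $2\theta$.
In this case, for $t<s$ we have
\begin{equation}\label{eq:straight}
j_t\ne j_s,\qquad d_{j_s}(j_t,j_{s-1})\le\theta,\qquad d_{j_t}(j_{t+1},j_s)\le\theta .
\end{equation}
Indeed, if $s-t\ge2$, then induction on $s-t$ gives $d_{j_{s-1}}(j_t,j_s)>\theta$, and \eqref{eq:projection} gives the first inequality.
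The second is symmetric.

Any two distinct elements are joined by a straight sequence whose consecutive terms are neighbors.
To see this, consider straight sequences joining them in which each interior term $j_s$ satisfies $d_{j_s}(j_t,j_{t'})>\Theta$ for some $t<s<t'$.
Take a longest one.
Its angles exceed $\Theta-2\theta$ by \eqref{eq:straight}.
If $d_i(j_s,j_{s+1})>\Theta$ for some $i$, insert $i$ between $j_s$ and $j_{s+1}$.
By \eqref{eq:projection}, the old angles decrease by at most $\theta$.
So we get a longer sequence of the same kind, a contradiction.

We now use induction on $m$.
If $m=3$, each term of the sum is at most $\Theta$.
If two non-consecutive elements are neighbors, they split $I$ into two shorter cycles whose sizes add up to $m+2$, and we apply the induction hypothesis and the triangle inequality.

So assume that $I=\{1,\dots,m\}$ with $m\ge4$, and that only consecutive elements are neighbors.
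By \eqref{eq:straight}, a sequence going twice around the cycle is not straight.
So we may assume that the angle at $m$ is at most $2\theta$.
The straight sequence of neighbors from $1$ to $m-1$ must then be $1,2,\dots,m-1$.
For $1<s<m-1$, the angle at $s$ is at most $2\theta+d_s(1,m)+d_s(m,m-1)\le3\Theta$.
The angle at $1$ is at most $d_1(m,m-1)+\theta\le3\Theta$, and similarly at $m-1$.
Thus the sum is at most $3\Theta m\le6\Theta(m-2)$.
\end{proof}

\subsection{Decomposition of a surface bounding a power}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $S$ has boundary and $\Mod(S)$ is not cyclic, then gluing a twice-punctured disk to each boundary component embeds $\Mod(S)$ in the mapping class group of a surface without boundary \cite[Theorem~3.18]{FM2012}.
If $\Mod(S)$ is finite or virtually free, then the theorem follows from \cite{DH1991}.
So we may assume that $S$ is as in Section~\ref{sec:geometry}.
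Let $\Gamma$ be given by Proposition~\ref{prop:subgroup}, and let $h,L$ be given for $g$ by Proposition~\ref{prop:height}.

Since $\Gamma$ is torsion-free, $p\ge1$.
Let $\Sigma$ be an oriented surface of genus $p$ with one boundary component.
There is a homomorphism $\psi\colon\pi_1(\Sigma)\to\Gamma$ taking the oriented boundary to $g^n$.
We must show that $\chi(\Sigma)\le-n$.

Give $\Sigma$ a hyperbolic metric with geodesic boundary.
We call the boundary components of its universal cover \emph{lines}, and let $l_0$ be the line through the base point.
To the line $l=\gamma l_0$ we attach the coset $\psi(\gamma)\langle g\rangle$.
This defines $\Omega_l$ and $\Lambda_l(r)$, the notion of touching lines, and a function $h_l$ up to adding a multiple of $L$.

An essential arc in $\Sigma$ has a lift joining two distinct lines $l,l'$.
Its \emph{cost} is the least length of a monotone path from $\Lambda_l(c)$ to $\Lambda_{l'}(c)$.
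The cost is zero exactly when $l$ and $l'$ touch.

Let $\mathcal A$ be a maximal family of disjoint, pairwise non-parallel, embedded essential arcs of cost zero; it may be empty.
Cutting $\Sigma$ along $\mathcal A$ gives \emph{pieces} $P$, and
\begin{equation}\label{eq:euler}
\sum_P\chi(P)=\chi(\Sigma)+|\mathcal A| .
\end{equation}
In each piece $P$, choose $1-\chi(P)$ disjoint arcs with ends on $\partial\Sigma$ which cut $P$ into a disk, and whose total cost is least possible.
We call them \emph{auxiliary arcs}.
All arcs are realized as geodesics orthogonal to $\partial\Sigma$.
For each arc of either kind, choose a lift and a monotone path realizing its cost, and translate this choice by $\psi$ to the other lifts.

Let $e$ be one of these arcs with an orientation.
Suppose that a lift runs from $l$ to $l'$, and that its path runs from $y$ to $x$.
The class of $h_l(y)-h_{l'}(x)$ in $\R/L\Z$ depends only on $e$.
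We choose a real representative $\delta(e)$ of it as follows, using a constant $R>0$, $R=O(1)$, to be fixed below.
Write $\bar e$ for the reverse of $e$.
\begin{itemize}
\item If $e$ is auxiliary, choose any representatives with $\delta(e)+\delta(\bar e)=0$.
\item If $e\in\mathcal A$ and the class has a representative in $[-R,R]$, choose that one.
We call such an arc \emph{level}.
Again $\delta(e)+\delta(\bar e)=0$.
\item For the other arcs of $\mathcal A$, choose $\delta(e)\in(R,L-R)$.
Then $\delta(e)+\delta(\bar e)=L$.
\end{itemize}

Fix a piece $P$, and lift its disk to a convex right-angled polygon $D$ in the universal cover.
In positive cyclic order, its sides lie on
\[
l_1,\ e_1,\ l_2,\ e_2,\ \dots,\ l_N,\ e_N ,
\]
where $l_1,\dots,l_N$ are distinct lines, the $e_i$ are lifts of arcs, and $N\ge3$.
Let $k$ be the number of $e_i$ coming from $\mathcal A$, and $t=t(P)$ the number of those which are level.
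Then $N=k+2-2\chi(P)$.
We abbreviate $h_{l_i},\Omega_{l_i},\Lambda_{l_i}$ to $h_i,\Omega_i,\Lambda_i$.

The path of $e_i$ runs from a point $y_i\in\Lambda_i(c)$ to a point $x_{i+1}\in\Lambda_{i+1}(c)$.
These two points coincide if $e_i$ comes from $\mathcal A$.
Put $\Delta_i=h_i(y_i)-h_i(x_i)$, and define $\nu(P)$ by
\begin{equation}\label{eq:winding}
L\,\nu(P)=\sum_{i=1}^N\delta(e_i)-\sum_{i=1}^N\Delta_i .
\end{equation}
Since $\sum\Delta_i=\sum\bigl(h_i(y_i)-h_{i+1}(x_{i+1})\bigr)$, the number $\nu(P)$ is an integer.

Now sum over all pieces.
The numbers $\Delta_i$ telescope along $\partial\Sigma$ and add up to $nL$.
Each non-level arc of $\mathcal A$ contributes $L$ to the sum of the $\delta(e_i)$, and every other arc contributes $0$.
Each level arc is counted twice in $\sum t(P)$.
Therefore
\begin{equation}\label{eq:total}
\sum_P\Bigl(\nu(P)+\frac{t(P)}2\Bigr)=|\mathcal A|-n .
\end{equation}
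By \eqref{eq:euler} and \eqref{eq:total}, it suffices to prove that every piece satisfies
\begin{equation}\label{eq:goal}
\nu(P)+\frac{t(P)}2\ge\chi(P).
\end{equation}

We begin by removing backtracking in the polygon $D$.
Color the indices $i$ for which $e_i$ comes from $\mathcal A$ with three colors, so that cyclically consecutive indices have different colors.
For each color in turn, and each $i$ of that color, replace the point $y_i=x_{i+1}$ by a median of the current points $x_i,y_i,y_{i+1}$.
After the three rounds we have $x_i,y_i\in\Lambda_i(4c)$ for all $i$.
Moreover,
\begin{equation}\label{eq:tight}
y_i=x_{i+1}\ \text{is $3c$--between $x_i$ and $y_{i+1}$, if $e_i$ comes from $\mathcal A$.}
\end{equation}
Indeed, this holds with constant $c$ when $y_i$ is chosen.
Afterwards each of $x_i,y_{i+1}$ is replaced at most once, by a point between itself and $y_i$, and this adds at most $c$ to the constant.

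From now on $x_i,y_i,\Delta_i$ refer to the new points.
If $e_i$ comes from $\mathcal A$, let $\varphi$ be $h_i-h_{i+1}$, shifted by a multiple of $L$ so that its value at the old point $y_i$ is $\delta(e_i)$.
Let $\delta_i$ be its value at the new point $y_i$.
If $e_i$ is auxiliary, put $\delta_i=\delta(e_i)$.
The two sums in \eqref{eq:winding} change by the same amount, so
\begin{equation}\label{eq:winding2}
L\,\nu(P)=\sum_{i=1}^N\delta_i-\sum_{i=1}^N\Delta_i .
\end{equation}
In the next three claims, the constants $O(1)$ do not depend on $R$, provided that $R+4c\le K/100$.

\begin{claim}\label{cl:jumps}
If $e_i$ is level, then $\delta_i\ge-R+O(1)$.
If $e_i$ comes from a non-level arc of $\mathcal A$, then $\delta_i\ge R+O(1)$.
\end{claim}

\begin{proof}
The function $\varphi$ has the form $h_u-h_v$ with $u,v\in\Gamma$.
So the first assertion follows from Proposition~\ref{prop:pace}.
For the second, suppose that $\delta_i<R<\delta(e_i)$.
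A monotone path from the old point to the new one lies in $\Lambda_i(5c)\cap\Lambda_{i+1}(5c)$, and it contains a point at which $\varphi$ is within $4c$ of $R$.
Apply Proposition~\ref{prop:pace} at that point.
\end{proof}

Let $\bar h_i=[h_i]_J$, where $J$ is the interval with endpoints $h_i(x_i)$ and $h_i(y_i)$.

\begin{claim}\label{cl:steps}
The function $\bar h_i$ changes by $O(1)$ at each step of the cyclic sequence $x_1,y_1,x_2,y_2,\dots,x_N,y_N$, except possibly at the step from $x_i$ to $y_i$.
\end{claim}

\begin{proof}
Any two of the lines $l_1,\dots,l_N$ are joined by a side or a diagonal of $D$.
A diagonal or an auxiliary side projects to an embedded arc, which is disjoint from the arcs of $\mathcal A$ and not parallel to any of them.
By the maximality of $\mathcal A$, two of these lines touch only if they are joined by a side coming from $\mathcal A$.

Consider a step from $x_j$ to $y_j$ with $j\ne i$.
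If $l_i$ and $l_j$ do not touch, apply Lemma~\ref{lem:apart}(1).
Otherwise we may assume by symmetry that $j=i+1$ and that $e_i$ comes from $\mathcal A$.
By \eqref{eq:tight} and Lemma~\ref{lem:hull}, $h_i(y_i)$ is within $6c$ of the interval with endpoints $h_i(x_i)$ and $h_i(y_{i+1})$.
Hence $|\bar h_i(y_{i+1})-\bar h_i(y_i)|\le6c$.

It remains to consider a step from $y_j$ to $x_{j+1}$ with $e_j$ auxiliary.
Suppose that $h_i$ changes by at least $4c_1$.
Then the path of $e_j$ has an interior vertex in $\Omega_i\subset\Lambda_i(c)$.
As this path realizes the cost of $e_j$, we have $i\ne j,j+1$.
The arcs in $D$ from $l_j$ to $l_i$ and from $l_i$ to $l_{j+1}$ both have smaller cost than $e_j$.

Let $e'$ be the other side of $D$ which projects to the same auxiliary arc as $e_j$.
It has the same cost as $e_j$, so it is neither of these two arcs.
Thus one of them is a diagonal separating $e'$ from $e_j$.
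Cutting $D$ along this diagonal and gluing $e_j$ to $e'$, we obtain a disk again.
So we may replace one auxiliary arc of $P$ by a cheaper one, a contradiction.
\end{proof}

\begin{claim}\label{cl:sides}
We have $\sum_i|\Delta_i|\le O(1)\cdot N$.
\end{claim}

\begin{proof}
If $N\le6$, this follows from Claim~\ref{cl:steps} by going around the polygon.
Let $N\ge7$.
We can cover $\Z/N$ by three subsets $I$, each maximal among subsets without two consecutive elements.
Such a set has at least three elements, and its successive elements differ by at most three.

For $i\in I$, put $d_i(j,l)=|\bar h_i(x_j)-\bar h_i(x_l)|$.
No two lines indexed by $I$ touch.
So Lemma~\ref{lem:apart}(2) gives \eqref{eq:projection} with $\theta=O(1)$.
By Claim~\ref{cl:steps}, successive elements of $I$ are neighbors for some $\Theta=O(1)$, and $d_i(i^-,i^+)=|\Delta_i|+O(1)$.
Now apply Lemma~\ref{lem:cycle} to each of the three sets.
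\end{proof}

In \eqref{eq:winding2}, the terms $\delta_i$ of the auxiliary sides cancel in pairs.
By Claims~\ref{cl:jumps} and \ref{cl:sides}, there is a positive constant $C=O(1)$, independent of $R$, such that
\begin{equation}\label{eq:estimate}
L\,\nu(P)\ge R(k-2t)-CN .
\end{equation}
We now fix $R=4C$, and require $K\ge100(R+4c)$.
In particular $L\ge400C$.
It remains to deduce \eqref{eq:goal}.

\smallskip\noindent
\textbf{Case 1}. $P$ is a disk.

Here $N=k\ge3$, and \eqref{eq:estimate} reads $L\,\nu(P)\ge C(3k-8t)$.
If $t\le1$, then the integer $\nu(P)$ is positive, so $\nu(P)\ge1$.
In general, $k\ge t$ gives $\nu(P)\ge-t/80$.
If $t=2$, then $\nu(P)\ge0$ by integrality, so $\nu(P)+t/2\ge1$.
If $t\ge3$, then $\nu(P)+t/2\ge39t/80>1$.

\smallskip\noindent
\textbf{Case 2}. $\chi(P)\le0$.

Since $L/2\ge2R$, the inequality \eqref{eq:estimate} gives
\[
L\Bigl(\nu(P)+\frac t2\Bigr)\ge Rk-CN=C\bigl(3k-2+2\chi(P)\bigr).
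\]
If $\chi(P)=0$, then $P\ne\Sigma$, so $k\ge1$ and the right-hand side is positive.
If $\chi(P)\le-1$, then the right-hand side is at least $4C\chi(P)\ge L\chi(P)$.

\smallskip
Thus \eqref{eq:goal} holds for every piece, and $n\le-\chi(\Sigma)=2p-1$.
In particular $p/n>1/2$ for every such expression of a power of $g$, so $\scl_\Gamma(g)\ge1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Let $\Gamma$ be as in Theorem~\ref{thm:main}.
A generalized torsion element $g$ of $\Gamma$ would satisfy $\scl_\Gamma(g)<1/2$ by \eqref{eq:IMT}, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:commutator}]
If $[a,b]=g^n$ with $g\in\Gamma$ and $n\ge1$, then Theorem~\ref{thm:main} with $p=1$ gives $n=1$.
The same theorem gives $\scl_H([a,b])\ge\scl_\Gamma([a,b])\ge1/2$.
The opposite inequality $\scl_H([a,b])\le1/2$ holds for a commutator in any group \cite{Ca2009}.
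\end{proof}

\end{document}
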